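\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ee}{\mathbf e}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\title[Controllability for subelliptic NLS]{Small-time global controllability for subelliptic nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equation $i\partial_tu+\Delta u=\pm|u|^{2m}u+f$, where $\Delta$ is a sub-Laplacian on a closed manifold. We prove that any smooth state can be steered exactly to any other, in an arbitrarily short time, by a smooth control supported in an arbitrary open set. This holds for $m\geq2$ on all contact and Engel manifolds and on Grushin tori, and for $m\geq1$ on all compact nilmanifolds of dimension at least two. In these geometries the linear equation may need a minimal time, or may not be controllable in any time. The proof uses resonant collisions of wave packets as sources acting outside the control region.
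\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
On a closed Riemannian manifold, the linear Schr\"odinger equation is exactly controllable in any positive time from an open set $\omega$ which meets every geodesic \cite{Le}. This principle breaks down for subelliptic operators. Burq and Sun \cite{BS} proved that, for $\partial_x^2+x^2\partial_y^2$ on a cylinder and a horizontal strip $\omega$, exact controllability in $L^2$ holds if and only if the time exceeds the length of the largest gap in $\omega$. Fermanian Kammerer and Letrouit \cite{FL} found a minimal time on quotients of groups of Heisenberg type. Letrouit and Sun \cite{LS} showed that no time is sufficient for $\partial_x^2+|x|^{2\gamma}\partial_y^2$ with $\gamma>1$. In each case the obstruction is a family of waves which oscillate in a degenerate direction and travel slowly.

It is natural to ask whether these obstructions persist for nonlinear equations. The usual methods cannot decide this. The large data theorems of Dehman, G\'erard and Lebeau \cite{DGL} and of Laurent \cite{La1} combine stabilization with local controllability. Both steps rest on linear observability, and the control time depends on the data (see \cite{La2}). Very recently, Niu and Xiang \cite{NX} obtained global exact controllability in arbitrarily small time for the cubic equation on the circle, where the linear equation is also controllable. In the subelliptic setting there is the further difficulty that dispersion is missing, which limits the Cauchy theory itself \cite{GG,GL}.

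We show that, for smooth data and in a large class of geometries, the nonlinearity removes every condition on the time, on the control region and on the size of the data.

\subsection{Subelliptic nonlinear Schr\"odinger equation}
Let $M$ be a closed connected manifold with a smooth positive density. Let $X_1,\dots,X_R$ be smooth real vector fields whose iterated brackets span $TM$. We write
$$\Delta=-\sum_lX_l^*X_l,\qquad p(\xi,\eta)=\sum_l\langle\xi,X_l\rangle\langle\eta,X_l\rangle,\qquad \xi^\sharp=\sum_l\langle\xi,X_l\rangle X_l,$$
as well as $p(\xi)=p(\xi,\xi)$ and $\nabla\varphi=(d\varphi)^\sharp$. Given an integer $m\geq1$ and $\sigma=\pm1$, we consider
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=F(u)+f,\qquad F(u)=\sigma|u|^{2m}u .
\end{equation}
We work under one of the following assumptions.
\begin{itemize}
\item[(A)] $m\geq2$, the distribution $\mathcal D=\operatorname{span}(X_1,\dots,X_R)$ has constant rank, and for every $x\in M$ and $w\in\mathcal D_x\setminus\{0\}$ there is $v\in\mathcal D_x$ with $[v,w]\neq0$ in $T_xM/\mathcal D_x$.
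\item[(B)] $m\geq2$, $M=\T^2$ and $\Delta=\partial_x^2+b(x)^2\partial_y^2$, where $\T=\R/2\pi\Z$ and $b$ is a smooth real function whose zeros have finite order.
\item[(C)] $m\geq1$, $M=\Gamma\backslash G$ is a compact nilmanifold of dimension at least two with its Haar measure, and the $X_l$ are left-invariant.
\end{itemize}
Assumption (A) involves neither the metric nor the density. It holds for contact distributions in every dimension, for Engel distributions, and for all rank two distributions with $[\mathcal D,\mathcal D]_x\not\subset\mathcal D_x$ at every point. The choice $b(x)=\sin x$ in (B) is the periodic version of the model of \cite{BS}. Assumption (C) includes the cubic equation on Heisenberg manifolds. None of the assumptions restricts the step.

\subsection{Main results}

\begin{thm}\label{main}
Assume (A), (B) or (C). Let $\omega\subset M$ be a non-empty open set and let $T>0$. For all $u_0,u_1\in C^\infty(M)$ there exist $f\in C_c^\infty((0,T)\times\omega)$ and a solution $u\in C^\infty([0,T]\times M)$ of \eqref{NLS} such that
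$$u(0)=u_0,\qquad u(T)=u_1 .$$
\end{thm}

The smoothness of the data does not account for this result, as the following elementary statement shows.

\begin{thm}\label{linear}
Let $\Delta$ be as in (B). Suppose that $b(x_0)=0$ and that $\overline\omega$ does not meet $\{x=x_0\}$. Then there is $u_0\in C^\infty(\T^2)$ such that, for every $T>0$ and $f\in L^2((0,T)\times\omega)$, the solution of $i\partial_tu+\Delta u=f$ with $u(0)=u_0$ satisfies $u(T)\neq0$.
\end{thm}

We know of no earlier exact controllability result for a nonlinear subelliptic Schr\"odinger equation. Several ideas of the proof have a history. Using the nonlinearity when the linearized system is not controllable is the principle of the return and power series methods \cite{Co} and of the Agrachev--Sarychev method \cite{AS}. The closest work is \cite{NX}, where one large WKB packet leaves $\omega$, shifts the phase of the solution and comes back. We use $2m+1$ packets, whose resonant interaction produces an additive source. The creation of a non-oscillating wave by resonance is due to Carles, Dumas and Sparber \cite{CDS1,CDS2}, who applied it to norm inflation. Quintic resonances in one dimension appear in \cite{GT,CK}, and colliding waves serve as artificial sources in the inverse problem of \cite{KLU}. Under (A) we exploit strongly curved geodesics. These are responsible for the non-observability theorem of Letrouit \cite{Let}, and here they bring the packets back. The last step is a Nash--Moser iteration (compare \cite{Be}) on successive time intervals, in the manner of \cite{LR}.

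\begin{rem}
We do not treat the cubic equation under the geometric assumptions of (A) and (B), because Lemma \ref{frequencies} is false for $m=1$. Nor do we treat manifolds with boundary, such as the cylinder of \cite{BS}. The construction loses derivatives, and we make no claim about data and controls in the same Sobolev space.
\end{rem}

\section{Reformulation of the problem and outline of the proofs}

\subsection{Approximate controlled solutions}
We put $n=2m+1$. In Sections 2--6 the functions come in families. The index of a family ranges over an arbitrary set, and a large number $\Lambda$ is attached to each index. Constants, including the lower bound required on $\Lambda$, never depend on the index. Derivatives are taken in a fixed finite atlas.

For a continuous function $\beta:M\to\R$ and $K\geq1$, we write $u\in S(\beta,K)$ if
$$|\partial^\alpha u(x)|\leq C_\alpha\Lambda^{-\beta(x)+K|\alpha|}\qquad\text{for all }\alpha\text{ and all }x\in M.$$

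\begin{defi}\label{path}
Let $\kappa,K\geq1$ and $a,N\geq0$. A \emph{path of type} $(\kappa,K,a,N)$ from $u$ to $u'$ consists of a time $\tau>0$, a control $f\in C_c^\infty((0,\tau)\times\omega)$ and a function $v$ on $[0,\tau]\times M$, smooth except for a bounded number of jumps in $t$, such that:
\begin{itemize}
\item[(P1)] $\tau\leq C\Lambda^{-nK}$ and $\int_0^\tau\|v(t)\|_{L^\infty}^{2m}dt\leq C$;
\item[(P2)] $|\partial_x^\alpha v|\leq C_\alpha\Lambda^{\kappa K(1+|\alpha|)}$ and $|\partial_{t,x}^\alpha f|\leq C_\alpha\Lambda^{\kappa K(1+|\alpha|)-a/\kappa}$;
\item[(P3)] the residual $i\partial_tv+\Delta v-F(v)-f$ (uniformly in $t$), the jumps of $v$, and the differences $v(0)-u$ and $v(\tau)-u'$ belong to $S(N,\kappa K)$.
\end{itemize}
The path is \emph{supported} in a set if $u$, $u'$ and all $v(t)$, $f(t)$ are supported there.
\end{defi}

The following rules are immediate. A bounded number of paths of one type can be concatenated without changing the type. The ends of a path can be modified by elements of $S(N,\kappa K)$. A path of type $(\kappa,K',a',N)$ with $K\leq K'\leq cK$ and $a'\geq a/c$ is also of type $(c\kappa,K,a,N)$. Finally, $\overline v(\tau-t)$ and $\overline f(\tau-t)$ form a path from $\overline{u'}$ to $\overline u$.

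Theorem \ref{main} will be deduced from the next statement.

\begin{prop}\label{erase}
Under the assumptions of Theorem \ref{main}, there is $\kappa$ such that, for all $K\geq1$ and $a,N\geq0$, every $u\in S(a-K,K)$ is joined to $0$ by a path of type $(\kappa,K,a,N)$.
\end{prop}

It is essential that $\kappa$ depends neither on $a$ nor on $N$. The case $a=0$ deals with large data, and large values of $a$ give small controls for small data.

\subsection{Outline of the proof of Proposition \ref{erase}}
Let $n$ packets of frequency $h^{-1}$ and amplitude $A$ meet at a point. They cross in a time of order $h$. If their phases are resonant, they leave behind a non-oscillating function of size $hA^n$. We make one packet very thin, so that this function can be prescribed through the amplitude of another. The remaining effects on the solution have relative size about $hA^{2m}$, which is small. Resonant phases are found in Section 3, and the collision is described to all orders in Section 4.

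Repeated collisions make the solution vanish near a point, provided that the packets can be created and removed. Under (B) and (C) they can be sent from $\omega$ to $\omega$ through any point. Under (A) we proceed by induction. A region which has been emptied can itself emit and absorb packets, by collisions at a still higher frequency. Some geodesic touches its boundary and comes back, so the region can be enlarged. This is done in Section 5.

In Section 6 we compare paths with exact solutions, and in Section 7 we iterate Proposition \ref{erase}. Theorem \ref{linear} is proved in Section 8.

\section{Resonant configurations}

Let $e_1,\dots,e_n$ be the canonical basis of $\Z^n$, and put
$$\ee=e_1+\dots+e_{m+1}-e_{m+2}-\dots-e_n,\qquad\mathcal K=\Z^n/\Z\ee .$$
The elements of $\mathcal K$ are called \emph{modes}. We call $e_1,\dots,e_n$ the \emph{pump modes}. The modes other than $0,e_1,\dots,e_n$ are called \emph{elliptic}. The subgroups $\Z e_j$ of $\mathcal K$ are infinite cyclic, and they intersect pairwise in $\{0\}$.

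\begin{defi}
A \emph{configuration} at $x_0$ consists, for $1\leq j\leq n$, of an interval $I_j=[s_j^-,s_j^+]$ with $s_j^-<0<s_j^+$, a curve $\gamma_j:I_j\to M$ with $\gamma_j(0)=x_0$, and a smooth real function $\varphi_j(s,x)$ defined near the graph of $\gamma_j$ in $\R\times M$, such that:
\begin{itemize}
\item[(R1)] $\partial_s\varphi_j+p(d_x\varphi_j)=0$, $p(d_x\varphi_j)\neq0$ and $\gamma_j'=2\nabla\varphi_j$;
\item[(R2)] for $i\neq j$ we have $\gamma_i'(0)\neq\gamma_j'(0)$, and $\gamma_i(s)\neq\gamma_j(s)$ if $0\neq s\in I_i\cap I_j$;
\item[(R3)] on some neighborhood of $(0,x_0)$ we have $\sum_j\ee_j\varphi_j=0$, so that $\varphi_k=\sum_jk_j\varphi_j$ is defined for $k\in\mathcal K$, and on this neighborhood
$$D_k:=-\partial_s\varphi_k-p(d_x\varphi_k)$$
has no zero if $k$ is elliptic.
\end{itemize}
The points $\gamma_j(s_j^\pm)$ are the \emph{end points} of the configuration.
\end{defi}

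For $k=le_j$, the phase $\varphi_k=l\varphi_j$ is defined near the whole graph of $\gamma_j$, and $D_k=(l-l^2)p(d_x\varphi_j)$ has no zero unless $l\in\{0,1\}$. If $x$ is close to $x_0$, the same phases and intervals define a configuration at $x$, with curves close to the $\gamma_j$.

\subsection{Collinear resonances}

\begin{lem}\label{frequencies}
Let $m\geq2$. There are distinct non-zero real numbers $c_1,\dots,c_n$ such that $\sum\ee_jc_j=\sum\ee_jc_j^2=0$, and $(\sum k_jc_j)^2\neq\sum k_jc_j^2$ for every elliptic mode $k$.
\end{lem}

\begin{proof}
We add a variable $c_0$, and set $\ee_0=-1$ and $k_0=1-k_1-\dots-k_n$. With sums over $0\leq j\leq n$, let
$$\mathcal L=\sum\ee_jc_j,\qquad\mathcal Q=\sum\ee_jc_j^2,\qquad q_k=\Big(\sum k_jc_j\Big)^2-\sum k_jc_j^2 .$$
The cone $\mathcal X=\{\mathcal L=\mathcal Q=0\}$ and the forms $q_k$ are invariant under adding one constant to all the $c_j$. We may therefore impose $c_0=0$ at the end.

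On the hyperplane $\{\mathcal L=0\}$, the form $\mathcal Q$ has signature $(m,m)$. It is indefinite, and it is irreducible since $2m\geq4$. Hence a polynomial which vanishes on a non-empty open subset of $\mathcal X$ is divisible by $\mathcal Q$ on this hyperplane. This does not happen for $c_i-c_j$ with $i\neq j$. By Baire's theorem, it suffices to check that it does not happen for $q_k$ with $k$ elliptic.

Suppose that $q_k=\lambda\mathcal Q+\mathcal L\sum\ee_jl_jc_j$, and let $y_j=\ee_jk_j$. The coefficients of $c_ic_j$ give $2y_iy_j=l_i+l_j$ for $i\neq j$. Thus $(y_i-y_j)(y_{i'}-y_{j'})=0$ for any four distinct indices. It follows that all the $y_j$, with at most one exception, are equal to one integer $y$. So $k=y\ee+te_i$ in $\Z^{n+1}$ for some $0\leq i\leq n$, and summing the entries gives $t=1$. Therefore $k$ is the zero mode or a pump mode.
\end{proof}

\begin{lem}\label{beam}
Let $m\geq2$. Let $\alpha$ be a closed real one-form on an open subset of $M$ with $p(\alpha)=1$, and let $\gamma$ be an injective integral curve of $\alpha^\sharp$. Then the curves $\gamma_j(s)=\gamma(2c_js)$, on any compact intervals around $0$ where they are defined, belong to a configuration at $\gamma(0)$.
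\end{lem}

\begin{proof}
The graph of $\gamma_j$ has a contractible neighborhood in $\R\times M$. Let $S_j$ be the primitive of $\alpha$ there which vanishes at $(0,\gamma(0))$, and let $\varphi_j=c_jS_j-c_j^2s$. Then (R1) is clear, (R2) follows from injectivity, and (R3) follows from Lemma \ref{frequencies}.
\end{proof}

\subsection{Grushin tori and nilmanifolds}

\begin{lem}\label{long}
Under (B) or (C), every point of $M$ has a configuration whose end points lie in $\omega$.
\end{lem}

\begin{proof}
Under (B), take $\alpha=(1-\eta^2b^2)^{1/2}dx+\eta\,dy$ with $\eta>0$ small. It is closed and $p(\alpha)=1$. The return map of $\alpha^\sharp=(1-\eta^2b^2)^{1/2}\partial_x+\eta b^2\partial_y$ to $\{x=0\}$ is the rotation by $\int_\T\eta b^2(1-\eta^2b^2)^{-1/2}dx$. This angle is continuous and strictly increasing in $\eta$, so we can choose it outside $2\pi\mathbb Q$. Every orbit is then injective, with both halves dense, and Lemma \ref{beam} applies.

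Under (C), let $\mathfrak g$ be the Lie algebra of $G$ and $\mathfrak a=\mathfrak g/[\mathfrak g,\mathfrak g]$. Then $\dim\mathfrak a\geq2$, and $M$ fibers over a torus with Lie algebra $\mathfrak a$. Each $\alpha\in\mathfrak a^*$ defines a closed one-form on $M$. Since the $X_l$ span $\mathfrak a$, the form $p$ is positive definite on $\mathfrak a^*$, and $\alpha\mapsto\alpha^\sharp$ induces an isomorphism of $\mathfrak a^*$ onto $\mathfrak a$. A nilflow is minimal if and only if the linear flow it induces on this torus is minimal \cite{AGH}. Hence the flow of $\alpha^\sharp$ is minimal for $\alpha$ outside a countable union of hyperplanes. Choose a $p$-orthonormal pair $\alpha_1,\alpha_2$ such that $\alpha_1$, $\alpha_2$ and $\alpha_1\pm\alpha_2$ avoid these hyperplanes. The four linear flows have no periodic orbit.

If $m\geq2$, we apply Lemma \ref{beam} to $\alpha_1$. If $m=1$, put $\alpha_3=\alpha_1+\alpha_2$, let $\gamma_j$ be the orbit of $2\alpha_j^\sharp$, and let $\varphi_j=S_j-p(\alpha_j)s$, with $S_j$ a primitive of $\alpha_j$ as above. Minimality lets us put the end points in $\omega$. Property (R2) holds already after projection to the torus. Finally, $\mathcal K=\Z e_1\oplus\Z e_2$ with $e_3=e_1+e_2$, and $D_k=k_1-k_1^2+k_2-k_2^2$ vanishes only for $k\in\{0,1\}^2$.
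\end{proof}

\subsection{Geodesics which come back}

\begin{lem}\label{convex}
Assume (A), and let $V$ be open with $\emptyset\neq V\neq M$. There are $x_0\notin V$, $r_0>0$ and a smooth function $S$ near $x_0$ with $p(dS)=1$, such that the integral curve $\gamma$ of $\nabla S$ with $\gamma(0)=x_0$ satisfies $\gamma(r)\in V$ for $0<|r|\leq r_0$.
\end{lem}

\begin{proof}
There are $x_0\notin V$ and a smooth real function $\psi$ near $x_0$ such that
$$\psi(x_0)=0,\qquad\{\psi<0\}\subset V,\qquad w:=\nabla\psi(x_0)\neq0 .$$
Otherwise each $X_l$ would be tangent to every coordinate ball in $V$ at the points where the ball touches $M\setminus V$. By Bony's theorem \cite{Bo}, the flow of such a field preserves the closed set $M\setminus V$. This contradicts the Chow--Rashevskii theorem.

By (A), there is $\xi_0\in T_{x_0}^*M$ with $[\xi_0^\sharp,w]\neq0$ modulo $\mathcal D_{x_0}$. After subtracting a multiple of $d\psi$ and normalizing, we have $p(\xi_0,d\psi)=0$ and $p(\xi_0)=1$. Choose a covector $\zeta$ which annihilates $\mathcal D_{x_0}$ but not $[\xi_0^\sharp,w]$. Let $\gamma$ be the projection of the Hamiltonian trajectory of $p/2$ issued from $\xi=\xi_0+\lambda\zeta$. The numbers $p_l=\langle\xi,X_l(x_0)\rangle$ do not depend on $\lambda$. Hamilton's equations give $(\psi\circ\gamma)'(0)=p(\xi,d\psi)=0$ and
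\begin{align*}
(\psi\circ\gamma)''(0)&=\sum_{i,l}p_ip_lX_iX_l\psi+\sum_{i,l}p_i(X_l\psi)\langle\xi,[X_i,X_l]\rangle\\
&=C+\lambda\langle\zeta,[\xi_0^\sharp,w]\rangle ,
\end{align*}
with $C$ independent of $\lambda$. We choose $\lambda$ to make this negative. Then $\gamma(r)\in V$ for small $r\neq0$. Since $\xi^\sharp\neq0$, the equation $p(dS)=1$ has a local solution with $dS(x_0)=\xi$, and $\gamma$ is an integral curve of $\nabla S$.
\end{proof}

\section{Collision of wave packets}

We fix a configuration at $x_0$ and a compact neighborhood $W$ of its curves. We consider two situations:
\begin{itemize}
\item[(I)] the end points belong to $\omega$;
\item[(II)] all the $I_j$ are equal to $[-s_*,s_*]$, and the end points belong to the interior of a compact set $E$ with $x_0\notin E$.
\end{itemize}
Put $H=20n(n+2)$.

\begin{prop}\label{collision}
Let $K\geq1$ and $a,N\geq0$, and let $\beta\geq a-K$ be continuous. Then $x_0$ has a compact neighborhood $Q$ with the following property. Let $K\leq K_0<K_1\leq2K$, and let $u,g\in S(\beta,K_0)$ with $\supp g\subset Q$. In situation (II), assume that $u=0$ on $E$. Then there are
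$$u'\in u+g+S(\beta+1,K_1)$$
and a path of type $(H,K,a,N)$ from $u+G_-$ to $u'+G_+$. Both $u'$ and the path are supported in $W\cup\supp u$. In situation (I), $G_\pm=0$. In situation (II), the functions $G_\pm\in S(a/n-HK,HK)$ are supported in $E$, and $G_-$ does not depend on $u$.
\end{prop}

The proof occupies the rest of this section.

\subsection{Parameters and supports}
Set
$$\nu=\Lambda^{2K},\qquad\mu=\nu^{-(n+2)},\qquad h=\mu^{5n}=\Lambda^{-HK/2},$$
$$w(x)=\Lambda^{-\beta(x)},\qquad\rho=w(x_0),\qquad A=(\rho/h)^{1/n},\qquad A_*=A+\Lambda^K .$$
Since $w\leq\Lambda^{K-a}$ and $hA^{2m}=h^{1/n}\rho^{2m/n}$, we have
\begin{equation}\label{param}
w\leq A_*,\qquad hA_*^{2m}\leq C\mu^4,\qquad\nu A\leq\Lambda^{-a/n}h^{-1},\qquad\nu A_*\leq2h^{-1}.
\end{equation}
We use the time $s=t/h-s_*$ in $I=[-s_*,s_*]$. In situation (I), $s_*$ is any number such that the $I_j$ lie in the interior of $I$. In this section, $U=O(c)$ means that
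$$|\partial_{s,x}^\alpha U|\leq C_\alpha\,c\,\Lambda^{K_1|\alpha|}\qquad\text{for all }\alpha,$$
where $c$ may be a function of $x$. Thus a derivative costs at most a factor $\nu$.

Fix an auxiliary Riemannian distance, and let $Y_j=\partial_s+2\nabla\varphi_j$. For small $\ell$, let $P_j(\ell)\subset I_j\times M$ be the union of the integral curves of $Y_j$ which are within distance $\ell$ of $x_0$ at $s=0$. Let $\mathcal C(\ell)=\{|s|+\dist(x,x_0)\leq\ell\}$. By (R2), $\dist(\gamma_i(s),\gamma_j(s))\geq|s|/C$ for $i\neq j$. So there is $C_0\geq1$ such that, for small $\ell$,
\begin{equation}\label{geometry}
P_i(\ell)\cap P_j(\ell)\subset\mathcal C(C_0\ell)\quad(i\neq j),\qquad\mathcal C(\ell)\subset P_j(C_0\ell).
\end{equation}

Choose a real function $z$ near the graph of $\gamma_1$ such that $Y_1z=0$ and
$$z=0,\qquad\partial_sz\neq0,\qquad Y_2z\neq0\qquad\text{at }(0,x_0).$$
For the last two conditions, it suffices that $d_xz(0,x_0)$ annihilates neither of the non-zero vectors $\gamma_1'(0)$ and $\gamma_2'(0)-\gamma_1'(0)$. Near $(0,x_0)$, the functions $(z,x)$ are coordinates, and $\Sigma=\{z=0\}$ is a graph over $x$ transversal to $Y_2$.

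In situation (I), let $\chi_j(s)$ be a smooth function supported in $I_j$, equal to $1$ on $I_j$ except within distance $\ell$ of its ends. In situation (II), let $\chi_j=1$. Fix an integer $q\geq15n+N$ and put $\ell'=C_0^{2q+3}\ell$. We fix $\ell$, independently of $\Lambda$, $K_0$ and $K_1$, so small that:
\begin{itemize}
\item \eqref{geometry} holds up to the scale $\ell'$, each $P_j(\ell')$ lies in the domain of $\varphi_j$, and these sets and $\mathcal C(\ell')$ project into $W$;
\item on $\mathcal C(\ell')$, property (R3) holds, $(z,x)$ are coordinates, $\chi_j=1$, $|s|<s_*$ and $|\beta-\beta(x_0)|\leq1$;
\item in situation (I), the part of $P_j(\ell')$ where $\chi_j\neq1$ projects into a compact subset of $\omega$;
\item in situation (II), the projection of $\mathcal C(\ell')$ misses $E$, and $P_j(\ell')\cap\{s=\pm s_*\}$ projects into the interior of $E$.
\end{itemize}
In particular, $\Lambda^{-1}\leq w/\rho\leq\Lambda$ on $\mathcal C(\ell')$.

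\subsection{The incoming packets}
Let $\mathcal T_k=\partial_s+2\nabla\varphi_k+\Delta\varphi_k$, so that $\mathcal T_0=\partial_s$. For $j\neq2$, fix a solution $\zeta_j$ of $\mathcal T_{e_j}\zeta_j=0$ which is independent of $\Lambda$, supported in $P_j(\ell)$, and non-zero at $(0,x_0)$. Write
$$\zeta=-i\sigma\,m!\,(m+1)!\;\zeta_1\cdots\zeta_{m+1}\overline{\zeta_{m+2}}\cdots\overline{\zeta_n}.$$
We define $\zeta_2$ by the equation $\mathcal T_{e_2}\zeta_2=0$ and the condition
\begin{equation}\label{data}
\rho\,\zeta/|\partial_sz|=g\quad\text{on }\Sigma,
\end{equation}
with $\zeta_2=0$ on the part of $\Sigma$ which is not above $Q$. Here $Q$ is chosen so small that the other $\zeta_j$ do not vanish on the part of $\Sigma$ above $Q$, and that this part lies in the interior of $P_2(\ell)\cap\mathcal C(\ell)$. Then $\zeta_2$ is supported in $P_2(\ell)$, and $|\partial^\alpha\zeta_2|\leq C_\alpha\Lambda^{1+K_0|\alpha|}$.

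Let $\delta=\Lambda^{-K_1}$, and let $J\geq3/(K_1-K_0)$ be an integer. Take $\vartheta\in C_c^\infty(\R)$ with integral $1$ and with vanishing moments of orders $1,\dots,J-1$. We put
$$B_1=A\delta^{-1}\vartheta(z/\delta)\zeta_1,\qquad B_j=A\zeta_j\quad(j\geq2).$$
Then $\mathcal T_{e_j}B_j=0$ and $B_j=O(\nu A)$. The function $\zeta$ is supported in $\mathcal C(C_0\ell)$. Using $z$ as the variable of integration, we see that
$$\mathcal M(s,x):=\rho\int_{-s_*}^s\delta^{-1}\vartheta(z/\delta)\,\zeta\,ds'$$
is $O(\Lambda\rho)$. It vanishes unless $x$ is in the projection of $\mathcal C(C_0\ell)$, so $\mathcal M=O(\nu w)$. By \eqref{data} and Taylor's formula in $z$, we have $\mathcal M(s_*)-g=O(\Lambda\rho(\delta\Lambda^{K_0})^J)$. Therefore
\begin{equation}\label{output}
\mathcal M(s_*)-g\in S(\beta+1,K_1).
\end{equation}

\subsection{Construction of the profiles}
A \emph{profile} is a family $U=(U_k)_{k\in\mathcal K}$ of smooth functions on $I\times M$, which vanish for $k$ outside a fixed finite set. It is \emph{$\ell$-admissible} if, for $k\neq0$,
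$$\supp U_k\subset\begin{cases}\mathcal C(C_0\ell)\cup P_j(\ell)&\text{if }k\in\Z e_j,\\ \mathcal C(C_0\ell)&\text{if }k\text{ belongs to none of the }\Z e_j .\end{cases}$$
For such a profile we set $[U]=\sum_kU_ke^{i\varphi_k/h}$ and
$$\mathcal N(U)_k=\sigma\sum_{k^1-k^2+\dots+k^n=k}U_{k^1}\overline{U_{k^2}}\cdots U_{k^n},\qquad\mathcal R(U)_k=h\mathcal N(U)_k-h\Delta U_k .$$
By \eqref{geometry}, a point outside $\mathcal C(C_0\ell)$ lies in at most one $P_j(\ell)$. Hence $\mathcal N(U)$ is $\ell$-admissible, $F([U])=[\mathcal N(U)]$, and
\begin{equation}\label{expand}
h\big((i\partial_t+\Delta)[U]-F([U])\big)=\sum_k\big(h^{-1}D_kU_k+i\mathcal T_kU_k-\mathcal R(U)_k\big)e^{i\varphi_k/h}.
\end{equation}
Note that $D_0=D_{e_j}=0$. Let $\mathcal T_0^{-1}$ and $\mathcal T_{e_j}^{-1}$ denote the solution operators of the transport equations with zero data at $s=-s_*$ and $s=s_j^-$ respectively. We define
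\begin{align*}
\Psi(U)_0&=u-i\mathcal T_0^{-1}\mathcal R(U)_0,\\
\Psi(U)_{e_j}&=\chi_j\big(B_j-i\mathcal T_{e_j}^{-1}\mathcal R(U)_{e_j}\big),\\
\Psi(U)_k&=hD_k^{-1}\big(\mathcal R(U)_k-i\mathcal T_kU_k\big)\qquad(k\text{ elliptic}).
\end{align*}
By \eqref{geometry}, $\Psi$ maps $\ell$-admissible profiles to $C_0^2\ell$-admissible profiles. So the iterates $U^0=\Psi(0)$ and $U^{l+1}=\Psi(U^l)$ are defined for $l\leq q$.

We say that a profile has \emph{size} $(\lambda,\lambda')$ if
$$U_k=O(\lambda w)\ \text{ when $k$ is not a pump mode},\qquad U_k=O(\lambda'A)\ \text{ when }k\neq0 .$$
Elliptic modes must satisfy both bounds.

\begin{lem}\label{contraction}
Let $U,U'$ be two of the iterates. If they have size $(\nu,\nu)$ and $U-U'$ has size $(\lambda,\lambda\mu^2)$, then $\Psi(U)-\Psi(U')$ has size $(\lambda\mu,\lambda\mu^3)$.
\end{lem}

\begin{proof}
The function $h\mathcal N(U)_k-h\mathcal N(U')_k$ is a finite sum of terms. Up to conjugations, each is $\pm h$ times a product of one component of $U-U'$ and $2m$ components of $U$ or $U'$. The first factor is $O(\lambda A_*)$ and the others are $O(\nu A_*)$.

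If $k\neq0$, some factor has a non-zero mode, and in its bound $A_*$ can be replaced by $A$. By \eqref{param}, the term is
$$O(\lambda\nu^{2m}hA_*^{2m}A)=O(\lambda\mu^3A).$$

Now let $k$ not be a pump mode. If the mode of some factor is not a pump mode, the same argument gives $O(\lambda\mu^3w)$. Otherwise all the factors have pump modes. These are not all equal, since $k$ is not a pump mode. The term is then supported in $\mathcal C(\ell')$, where it is
$$O(\lambda\mu^2\nu^{2m}hA^n)=O(\lambda\mu^2\nu^{2m}\rho)=O(\lambda\mu w).$$

The operators $h\Delta$ and $h\mathcal T_k$ gain at least a factor $h\nu^2\leq\mu$. The operator $\mathcal T_{e_j}^{-1}$ preserves bounds by a constant. The operator $\mathcal T_0^{-1}$ acts at fixed $x$, so it preserves bounds by a multiple of $w$. The lemma follows.
\end{proof}

The profile $U^0$ has size $(\nu,\nu)$. We estimate $h\mathcal N(U^0)_k$ in the same way. It is $O(\nu^n\mu^4A)=O(\mu^3A)$ for $k\neq0$. If $k$ is not a pump mode, the terms containing $u$ are $O(\mu^3w)$, and the terms made only of pump modes are $O(\nu^{n+1}w)$. For elliptic $k$, the latter are multiplied by another factor $h$ in $\Psi$.

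Consider the terms made only of pump modes for $k=0$. The alternating sum of their modes in $\Z^n$ is a multiple of $\ee$ whose entries add up to $1$, so it equals $\ee$. Hence each of $B_1,\dots,B_{m+1},\overline{B_{m+2}},\dots,\overline{B_n}$ occurs exactly once. There are $m!\,(m+1)!$ such terms. Since $hA^n=\rho$, their contribution to $U^1_0$ is exactly $\mathcal M$.

Thus $U^1-U^0$ is the sum of $\mathcal M$, in the mode $0$, and a profile of size $(\mu,\mu^3)$. By induction and Lemma \ref{contraction}, all the iterates have size $(\nu,\nu)$, and
\begin{equation}\label{differences}
U^{l+1}-U^l\ \text{ has size }(\nu\mu^l,\nu\mu^{l+2}),\qquad U_0^q=u+\mathcal M+O(\nu\mu w).
\end{equation}

\subsection{End of the proof of Proposition \ref{collision}}
Let $\tau=2s_*h$, $v=[U^q]$ and $u'=U_0^q(s_*)$. Since $\nu\mu\leq\Lambda^{-1}$, \eqref{output} and \eqref{differences} give $u'\in u+g+S(\beta+1,K_1)$. Define
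$$f=h^{-1}\sum_j\Big(i\chi_j'\big(B_j-i\mathcal T_{e_j}^{-1}\mathcal R(U^q)_{e_j}\big)+(\chi_j-1)\mathcal R(U^q)_{e_j}\Big)e^{i\varphi_j/h}.$$
By the choice of $\ell$, we have $f\in C_c^\infty((0,\tau)\times\omega)$, and $f=0$ in situation (II). From \eqref{expand} and the definition of $\Psi$,
$$i\partial_tv+\Delta v-F(v)-f=h^{-1}\sum_ke^{i\varphi_k/h}\mathcal P_k(U_k^q-U_k^{q+1}),$$
where $\mathcal P_k=h^{-1}D_k$ for elliptic $k$, and $\mathcal P_k=i\mathcal T_k$ otherwise. By \eqref{param} and \eqref{differences}, the right side is bounded by $Ch^{-3}\mu^q\leq C\Lambda^{-N}$. Moreover $|v|\leq C\nu A_*$, $|f|\leq Ch^{-1}\nu A$ and $h(\nu A_*)^{2m}\leq C$. In these bounds an $x$-derivative costs $h^{-1}$, and a $t$-derivative costs $h^{-2}=\Lambda^{HK}$. With \eqref{param}, this proves the estimates of Definition \ref{path} for $\kappa=H$. All the iterates vanish for $x\notin W\cup\supp u$.

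It remains to identify the ends. In situation (I), all non-zero modes vanish at $s=\pm s_*$, so $v(0)=u$ and $v(\tau)=u'$. In situation (II), only pump modes are present above the interior of $E$. This follows by induction on $l$. Indeed, $u=0$ there, distinct pump modes have disjoint supports there, and the other components of $\Psi$ act locally in $x$. So the elliptic modes vanish at $s=\pm s_*$, and we can take
$$G_-=\sum_jB_je^{i\varphi_j/h}\Big|_{s=-s_*},\qquad G_+=\sum_jU^q_{e_j}e^{i\varphi_j/h}\Big|_{s=s_*}.$$
These are supported in $E$, and they belong to $S(a/n-HK,HK)$ by \eqref{param}. \qed

\section{Emptying a region}

\begin{defi}\label{good}
Let $V\subset M$ be open. A compact set $E\subset V$ \emph{can be emptied inside} $V$ if there are $\kappa\geq1$ and a compact set $E'\subset V$ with the following property. For all $K\geq1$ and $a,N\geq0$, all continuous $\beta\geq a-K$ and all $u\in S(\beta,K)$, there is a path of type $(\kappa,K,a,N)$, supported in $E'\cup\supp u$, from $u$ to some $u'\in S(\beta,\kappa K)$ which vanishes on $E$.

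We call $V$ \emph{good} if each of its points has a compact neighborhood which can be emptied inside $V$.
\end{defi}

A union of good sets is good. The weight $\beta$ records which regions are already empty, through two operations.
\begin{itemize}
\item \emph{Raising the weight.} If $u\in S(\beta,K)$ vanishes on a fixed neighborhood of a compact set $E$, then $u\in S(\beta',K)$ for a continuous $\beta'\geq\beta$ with $\beta'\geq N$ near $E$.
\item \emph{Cutting.} If $u\in S(\beta,K)$ and $\beta\geq N$ near $E$, multiplication by a fixed cutoff makes $u$ vanish near $E$. This changes $u$ by an element of $S(N,K)$, and the result is still in $S(\beta,K)$.
\end{itemize}

\subsection{Creation and removal of packets}

\begin{lem}\label{service}
Let $V$ be good and let $E\subset V$ be compact.
\begin{enumerate}
\item The set $E$ can be emptied inside $V$.
\item There are $\kappa$ and a compact set $E'$, with $E\subset E'\subset V$, such that the following holds for all $K,a,N$. If $G\in S(a-K,K)$ is supported in $E$, there are paths from $G$ to $0$ and from $0$ to $G$, of type $(\kappa,K,a,N)$ and supported in $E'$.
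\end{enumerate}
\end{lem}

\begin{proof}
(1) Cover $E$ by finitely many compact sets $E_i$, each having a compact neighborhood $\widetilde E_i$ which can be emptied inside $V$. For each $i$ in turn, empty $\widetilde E_i$ and raise the weight near $E_i$. At the end the weight is at least $N$ near $E$, and we cut. The number of steps depends only on $E$ and $V$, and so does the resulting $\kappa$.

(2) Let $\widetilde E\subset V$ be a compact neighborhood of $E$. Take a continuous $\beta\geq a-K$ which equals $a-K$ on $E$ and is at least $N$ outside $\widetilde E$. Then $G\in S(\beta,K)$. Emptying $\widetilde E$ leads to a state in $S(N,\kappa K)$, which may be replaced by $0$. For the second path, apply this to $\overline G$ and reverse the time.
\end{proof}

While packets are created or removed, the rest of the solution evolves freely.

\begin{lem}\label{wait}
Let $u\in S(\beta,K)$ with $\beta\geq-K$, and let $\tau\leq C\Lambda^{-nK}$. For every $N$ there is a smooth function $v$ on $[0,\tau]\times M$, with $v(0)=u$ and $\supp v(t)\subset\supp u$, such that, uniformly in $t$,
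$$v(t)-u\in S(\beta+1,K),\qquad i\partial_tv+\Delta v-F(v)\in S(N,K).$$
\end{lem}

\begin{proof}
Put $v^0=u$ and $v^{l+1}=u+i\int_0^t(\Delta v^l-F(v^l))\,dt'$. Since $\tau(\Lambda^{2K}+\Lambda^{2mK})\leq C\Lambda^{-K}$, induction gives $v^{l+1}-v^l\in S(\beta+(l+1)K,K)$. The residual of $v^{l+1}$ is $\Delta(v^{l+1}-v^l)-F(v^{l+1})+F(v^l)$. It belongs to $S(N,K)$ for large $l$.
\end{proof}

\subsection{The local step}

\begin{lem}\label{local}
Let $V_1$ be open, and suppose that $x_0$ has a configuration whose curves lie in $V_1$. Assume one of the following:
\begin{itemize}
\item[(I)] the end points belong to $\omega$;
\item[(II)] all the $I_j$ are equal to $[-s_*,s_*]$, and the end points belong to a good set $V\subset V_1$ with $x_0\notin V$.
\end{itemize}
Then $x_0$ has a compact neighborhood which can be emptied inside $V_1$.
\end{lem}

\begin{proof}
Let $W\subset V_1$ be a compact neighborhood of the curves. In case (II), let $E\subset V$ be a compact neighborhood of the end points, let $E'$ be given by Lemma \ref{service}(2), and let $E''\subset V$ be a compact neighborhood of $E'$. Choose a compact neighborhood $\Omega$ of $x_0$, disjoint from $E''$ in case (II), such that Proposition \ref{collision} applies at every $x\in\Omega$ with the same $W$ and $E$. These sets do not depend on $K,a,N,\beta$.

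Let $u\in S(\beta,K)$ with $\beta\geq a-K$. In case (II), we first empty $E''$ inside $V$ and raise the weight. After multiplying $K$ by a fixed constant, we may thus assume that $\beta\geq N$ near $E'$.

Let $x\in\Omega$, let $Q_x$ be given by Proposition \ref{collision}, and let $\chi$ be a fixed smooth function supported in $Q_x$. Let $K\leq K_0<K_1\leq2K$. We claim that any $u\in S(\beta,K_0)$ can be joined to some $u'\in S(\beta,K_1)$ such that
\begin{equation}\label{step}
u'-(1-\chi)u\ \text{ satisfies the bounds of }S(\beta+1,K_1)\text{ on }\Omega .
\end{equation}
The path has type $(\kappa_0,K,a,N)$ for a fixed $\kappa_0$. It is supported in $W\cup\supp u$ in case (I), and in $W\cup E'\cup\supp u$ in case (II).

In case (I), this is Proposition \ref{collision} with $g=-\chi u$. In case (II) there are three stages, and all cuts modify the state only in $E''$.
\begin{enumerate}
\item Cut $u$ near $E'$, and let $G_-$ be associated with $g=-\chi u$. Lemma \ref{service}(2) gives a path from $0$ to $G_-$, supported in $E'$, of type $(\kappa_1,HK,a/n,N)$ with $\kappa_1$ fixed. Its duration is at most $C\Lambda^{-nHK}$. Add to it the function given by Lemma \ref{wait} for $u$. The two supports are disjoint, so the sum is a path from $u$ to $\widetilde u+G_-$. Here $\widetilde u-u\in S(\beta+1,K_0)$, and $\widetilde u=0$ near $E'$.
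\item Apply Proposition \ref{collision} to $\widetilde u$ and $g$. This is possible because $G_-$ depends only on $g$. We arrive at $u''+G_+$ with $u''\in\widetilde u+g+S(\beta+1,K_1)$.
\item Cut $u''$ near $E'$, and remove $G_+$ by Lemmas \ref{service}(2) and \ref{wait}, as in the first stage.
\end{enumerate}
This proves the claim, with $\kappa_0=H\kappa_1$.

Choose finitely many such functions $\chi_i$ with $\prod_i(1-\chi_i)=0$ near $\Omega$, and apply the claim to each of them in turn. We call this a round. Let $0\leq\psi\leq1$ be a fixed continuous function, supported in $\Omega$ and equal to $1$ near $x_0$. By \eqref{step}, a round improves the weight from $\beta$ to $\beta+\psi$. We perform $\lceil N+K\rceil$ rounds, taking the successive exponents $K_0<K_1<\cdots$ from an increasing sequence in $[K,2K]$. The weight is then at least $N$ on $\{\psi=1\}$, and we cut on a smaller fixed neighborhood of $x_0$.

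The number of steps does not depend on $\Lambda$, and all steps have the same type. So this number affects the constants, but not $\kappa$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{erase}]
By Lemma \ref{service}(1), it suffices to show that $M$ is good. Under (B) or (C), this follows from Lemma \ref{long} and case (I) of Lemma \ref{local}.

Assume (A). Near every point, $p(dS)=1$ has a smooth solution. By Lemma \ref{beam}, every point of $\omega$ has a configuration whose curves lie in $\omega$. Hence $\omega$ is good. Let $V$ be the union of all good sets, and suppose that $V\neq M$.

Take $x_0,S,r_0$ as in Lemma \ref{convex}. After decreasing $r_0$, we have coordinates $(r,y)$, centered at $x_0$ and defined near $\gamma([-r_0,r_0])$, in which $\nabla S=\partial_r$. Define $s_*$ and $r_1$ by
$$2s_*\max_j|c_j|=r_0/2,\qquad r_1=s_*\min_j|c_j| .$$
For small $\epsilon>0$, the set $\{r_1\leq|r|\leq r_0,\ |y|\leq\epsilon\}$ is contained in $V$. Put
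$$V_1=V\cup\{|r|<r_1,\ |y|<\epsilon\}.$$
If $(r,y)\in V_1\setminus V$, the curves $s\mapsto(r+2c_js,y)$, $|s|\leq s_*$, stay in $V_1$ and have their end points in $V$. By Lemma \ref{beam} and case (II) of Lemma \ref{local}, $V_1$ is good. Since $x_0\in V_1\setminus V$, this contradicts the definition of $V$.
\end{proof}

\section{Stability estimate}

From now on $s$ denotes a non-negative integer, and $\|u\|_s=\|(1-\Delta)^{s/2}u\|_{L^2}$. These norms are preserved by $e^{it\Delta}$. We use the subelliptic estimates of H\"ormander \cite{Ho} and Rothschild--Stein \cite{RS} in the following standard form. If $X_I$ denotes a product of $|I|$ of the fields $X_l$, then for some integer $d\geq1$ and all $s,k$,
\begin{equation}\label{RS}
\|u\|_s\simeq\sum_{|I|\leq s}\|X_Iu\|_{L^2},\qquad\|u\|_{C^k}\leq C_k\|u\|_{d(k+1)} .
\end{equation}
It follows that, for $s\geq2d$,
\begin{equation}\label{tame}
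\|uv\|_s\leq C_s\big(\|u\|_d\|v\|_s+\|u\|_s\|v\|_d\big).
\end{equation}
Indeed, if $|I|\leq|J|$ and $|I|+|J|\leq s$, then $\|X_Iu\,X_Jv\|_{L^2}\leq C\|u\|_{|I|+d}\|v\|_{s-|I|}$. The two indices lie in $[d,s]$ and add up to $s+d$, so \eqref{tame} follows by interpolation. In particular, for smooth data and controls, \eqref{NLS} has a unique local smooth solution. It can be continued as long as $\|u\|_{2d}$ stays bounded.

\begin{lem}\label{stability}
Consider a path $(\tau,v,f)$ of type $(\kappa,K,a,N)$ from $v_0$ to $0$. Put
$$L=n\kappa K,\qquad N_0=(2d+1)L+1,\qquad\mathcal E_s(r)=\|r\|_0+\Lambda^{-Ls}\|r\|_s .$$
Assume that $N\geq N_0$, that $u_0$ is smooth, and that $\mathcal E_{2d}(u_0-v_0)\leq C\Lambda^{-N_0}$. Then, for large $\Lambda$, the solution of \eqref{NLS} with $u(0)=u_0$ is smooth on $[0,\tau]$, and
$$\mathcal E_s(u(\tau))\leq C_s\big(\Lambda^{-N}+\mathcal E_s(u_0-v_0)\big),\qquad s\geq2d .$$
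\end{lem}

\begin{proof}
Let $r=u-v$. The difference $F(v+r)-F(v)$ is a sum of terms $P\,r^{(j)}$, with $1\leq j\leq n$. Here $r^{(j)}$ is a monomial of degree $j$ in $(r,\overline r)$, and $P$ is a monomial of degree $n-j$ in $(v,\overline v)$. By (P2), $|P|\leq C\Lambda^L$, and
$$|X_IP|\leq C\Lambda^{\kappa K(2m+|I|)}\leq C\Lambda^{L|I|}\qquad\text{for }|I|\geq1.$$
By interpolation, $\Lambda^{-L|I|}\|X_Ir\|_{L^2}\leq C\mathcal E_s(r)$ for $|I|\leq s$. The Leibniz rule and \eqref{tame} then give
$$\mathcal E_s(P\,r^{(j)})\leq C_s(1+\|P\|_{L^\infty})\|r\|_{2d}^{j-1}\mathcal E_s(r).$$
As long as $\mathcal E_{2d}(r)\leq\Lambda^{1-N_0}$, we have $\Lambda^L\|r\|_{2d}\leq1$, and therefore
$$\mathcal E_s\big(F(v+r)-F(v)\big)\leq C_s\big(1+\|v\|_{L^\infty}^{2m}\big)\mathcal E_s(r).$$
Each error in (P3) has $\mathcal E_s$-norm at most $C_s\Lambda^{-N}$. By Duhamel's formula, Gronwall's lemma and (P1),
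$$\mathcal E_s(r(t))\leq C_s\big(\Lambda^{-N}+\mathcal E_s(u_0-v_0)\big).$$
For $s=2d$ the right side is at most $C\Lambda^{-N_0}$. For large $\Lambda$, the condition $\mathcal E_{2d}(r)\leq\Lambda^{1-N_0}$ thus persists up to $t=\tau$, also across the jumps. Since $v(\tau)\in S(N,\kappa K)$, the lemma follows.
\end{proof}

\section{Iteration argument and the proof of Theorem \ref{main}}

\begin{prop}\label{stage}
There are integers $L\geq1$ and $s_1\geq2$, and constants $C_j$ for $j\geq s_1$, with the following property. Let $\Lambda\geq C_j$ and $a\in\{0,\dots,j\}$, and let $u_0\in C^\infty(M)$ satisfy
\begin{equation}\label{hyp}
\|u_0\|_0\leq\Lambda^{1-a},\qquad\|u_0\|_{s_1}\leq\Lambda^{s_1/2}.
\end{equation}
Then there are $\tau\in(0,\Lambda^{-1}]$, $f\in C_c^\infty((0,\tau)\times\omega)$ and a smooth solution of \eqref{NLS} on $[0,\tau]$ with $u(0)=u_0$ such that, for $s_1\leq s\leq j$,
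\begin{gather}
\|u(\tau)\|_0+\Lambda^{-Ls}\|u(\tau)\|_s\leq C_j\big(\Lambda^{-j}+\Lambda^{-s}\|u_0\|_s\big),\label{gain}\\
\|f\|_{C^s}\leq C_j\Lambda^{L(s+1)-a/L}.\label{cost}
\end{gather}
\end{prop}

\begin{proof}
Let $\kappa$ be an integer as in Proposition \ref{erase}, and let $K=d+1$. Take $L,N_0$ as in Lemma \ref{stability}, and $s_1=2N_0$. For fixed $j$ and $a$, we use as index set all pairs $(\Lambda,u_0)$ satisfying \eqref{hyp}. This makes the constants uniform.

Put $v_0=\mathbf 1_{[0,\Lambda^2]}(1-\Delta)u_0$. By \eqref{RS}, $v_0\in S(a-K,K)$. So there is a path of type $(\kappa,K,a,j)$ from $v_0$ to $0$. The spectral theorem gives $\mathcal E_s(u_0-v_0)\leq2\Lambda^{-s}\|u_0\|_s$, and hence
$$\mathcal E_{2d}(u_0-v_0)\leq C\mathcal E_{s_1}(u_0-v_0)\leq C\Lambda^{-N_0}.$$
Lemma \ref{stability} yields \eqref{gain}. The bounds on $\tau$ and $f$ follow from (P1) and (P2).
\end{proof}

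\begin{proof}[Proof of Theorem \ref{main}]
We replace $\omega$ by a non-empty open set with compact closure in it, and we first steer $u_0$ to $0$. Let $\Lambda_{q+1}=\Lambda_q^{2L+2}$. Take $\Lambda_0\geq\max(2,C_{s_1})$ so large that $\sum_q\Lambda_q^{-1}<T$, and that \eqref{hyp} holds with $\Lambda=\Lambda_0$ and $a=0$. Choose a non-decreasing sequence of integers $j_q\geq s_1$ which tends to infinity and satisfies $C_{j_q}\leq\Lambda_q$.

We construct states $u^q$ by induction, starting from $u^0=u_0$. Let $a_q$ be the largest integer in $[0,j_q]$ such that $\|u^q\|_0\leq\Lambda_q^{1-a_q}$. Proposition \ref{stage}, with the parameters $\Lambda_q,j_q,a_q$, gives a time $\tau_q$, a control $f_q$ and a final state $u^{q+1}$. Put $y_q(s)=\Lambda_q^{-s}\|u^q\|_s$. For $s_1\leq s\leq j_q$, \eqref{gain} implies
\begin{align}
\|u^{q+1}\|_0&\leq\Lambda_q\big(\Lambda_q^{-j_q}+y_q(s)\big),\label{low}\\
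y_{q+1}(s)&\leq\Lambda_{q+1}^{-s/2}\Lambda_q^{1-s}\big(1+y_q(s)\big).\label{high}
\end{align}
Taking $s=s_1$ shows that $u^{q+1}$ satisfies \eqref{hyp} with $\Lambda=\Lambda_{q+1}$ and $a=0$. So the induction can be continued.

Fix $s\geq s_1$. Once $j_q\geq s$, \eqref{high} gives $y_{q+1}(s)\leq(1+y_q(s))/2$, so the sequence $y_q(s)$ is bounded. Using \eqref{high} again, we get $y_q(s)\leq\Lambda_q^{-s/2}$ for large $q$. Since $s$ is arbitrary and $j_q\to\infty$, \eqref{low} shows that $\|u^q\|_0$ decays faster than every power of $\Lambda_q^{-1}$. By interpolation, $\|u^q\|_s\to0$ for every $s$. Moreover $a_q\to\infty$, so $\|f_q\|_{C^s}\to0$ for every $s$, by \eqref{cost}.

We concatenate the controls and the solutions on $[0,T_*)$, where $T_*=\sum_q\tau_q<T$. All derivatives of the control tend to $0$ as $t\to T_*$, so its extension by $0$ is smooth. For $s\geq2d$ and large $q$, Duhamel's formula and \eqref{tame} bound $\|u(t)\|_s$ on the $q$-th interval by $C_s(\|u^q\|_s+\|f_q\|_{C^s})$. Hence $u(t)\to0$ in $C^\infty(M)$ as $t\to T_*$. The extension of $u$ by $0$ is therefore a smooth solution on $[0,T]$, and it vanishes near $t=T$.

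Finally, we apply this result in time $T/2$ to $u_0$ and to $\overline{u_1}$. We transform the second solution and its control by $(u,f)\mapsto(\overline u(T-t),\overline f(T-t))$, and join the two pieces at $T/2$.
\end{proof}

\section{Counterexample to the controllability of the linear equation}

\begin{proof}[Proof of Theorem \ref{linear}]
Let $J$ be a compact interval centered at $x_0$, such that $J\times\T$ misses $\omega$ and $x_0$ is the only zero of $b$ in $J$. Let $\psi_k$ be the normalized first Dirichlet eigenfunction of $-\partial_x^2+k^2b^2$ on $J$, with eigenvalue $\lambda_k$. A test function of width $k^{-1/2}$ shows that $\lambda_k=O(k)$. By Agmon's estimate \cite{Ag}, $\psi_k$ is exponentially small in $H^1$ outside any fixed neighborhood of $x_0$.

Let $\theta$ be a cutoff supported in the interior of $J$ and equal to $1$ near $x_0$. Let $\Phi_k$ be the $L^2$-normalization of $\theta(x)\psi_k(x)e^{iky}$. These functions are orthonormal, they vanish on $\omega$, and
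$$\|(\Delta+\lambda_k)\Phi_k\|_{L^2}\leq Ce^{-2ck}$$
for some $c>0$. Each derivative of $\Phi_k$ grows at most polynomially in $k$, so $u_0=\sum_{k\geq1}e^{-ck}\Phi_k$ is smooth.

Let $u$ solve the linear equation with datum $u_0$ and a control in $L^2((0,T)\times\omega)$. Then
$$\Big|\frac{d}{dt}\Big(e^{i\lambda_kt}(u(t),\Phi_k)_{L^2}\Big)\Big|\leq Ce^{-2ck}\|u(t)\|_{L^2}.$$
If $u(T)=0$, we obtain $e^{-ck}\leq CTe^{-2ck}\sup_t\|u(t)\|_{L^2}$ for all $k$, which is impossible.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ag} S. Agmon, \emph{Lectures on exponential decay of solutions of second-order elliptic equations}, Math. Notes 29, Princeton University Press, 1982.
\bibitem{AS} A. Agrachev and A. Sarychev, \emph{Navier--Stokes equations: controllability by means of low modes forcing}, J. Math. Fluid Mech. 7 (2005).
\bibitem{AGH} L. Auslander, L. Green and F. Hahn, \emph{Flows on homogeneous spaces}, Ann. of Math. Studies 53, Princeton University Press, 1963.
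\bibitem{Be} K. Beauchard, \emph{Local controllability of a 1-D Schr\"odinger equation}, J. Math. Pures Appl. 84 (2005).
\bibitem{Bo} J.-M. Bony, \emph{Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es}, Ann. Inst. Fourier 19 (1969).
\bibitem{BS} N. Burq and C. Sun, \emph{Time optimal observability for Grushin Schr\"odinger equation}, Anal. PDE 15 (2022).
\bibitem{CDS1} R. Carles, E. Dumas and C. Sparber, \emph{Multiphase weakly nonlinear geometric optics for Schr\"odinger equations}, SIAM J. Math. Anal. 42 (2010).
\bibitem{CDS2} R. Carles, E. Dumas and C. Sparber, \emph{Geometric optics and instability for NLS and Davey--Stewartson models}, J. Eur. Math. Soc. 14 (2012).
\bibitem{CK} R. Carles and T. Kappeler, \emph{Norm-inflation for periodic NLS equations in negative Sobolev spaces}, arXiv:1507.04218.
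\bibitem{Co} J.-M. Coron, \emph{Control and nonlinearity}, Math. Surveys Monogr. 136, Amer. Math. Soc., 2007.
\bibitem{DGL} B. Dehman, P. G\'erard and G. Lebeau, \emph{Stabilization and control for the nonlinear Schr\"odinger equation on a compact surface}, Math. Z. 254 (2006).
\bibitem{FL} C. Fermanian Kammerer and C. Letrouit, \emph{Observability and controllability for the Schr\"odinger equation on quotients of groups of Heisenberg type}, J. \'Ec. polytech. Math. 8 (2021).
\bibitem{GL} L. Gassot and M. Latocca, \emph{Probabilistic local well-posedness for the Schr\"odinger equation posed for the Grushin Laplacian}, arXiv:2103.03560.
\bibitem{GG} P. G\'erard and S. Grellier, \emph{The cubic Szeg\H{o} equation}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010).
\bibitem{GT} B. Gr\'ebert and L. Thomann, \emph{Resonant dynamics for the quintic nonlinear Schr\"odinger equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 29 (2012).
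\bibitem{Ho} L. H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math. 119 (1967).
\bibitem{KLU} Y. Kurylev, M. Lassas and G. Uhlmann, \emph{Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations}, Invent. Math. 212 (2018).
\bibitem{La1} C. Laurent, \emph{Global controllability and stabilization for the nonlinear Schr\"odinger equation on some compact manifolds of dimension 3}, SIAM J. Math. Anal. 42 (2010).
\bibitem{La2} C. Laurent, \emph{Internal control of the Schr\"odinger equation}, Math. Control Relat. Fields 4 (2014).
\bibitem{Le} G. Lebeau, \emph{Contr\^ole de l'\'equation de Schr\"odinger}, J. Math. Pures Appl. 71 (1992).
\bibitem{LR} G. Lebeau and L. Robbiano, \emph{Contr\^ole exact de l'\'equation de la chaleur}, Comm. Partial Differential Equations 20 (1995).
\bibitem{Let} C. Letrouit, \emph{Subelliptic wave equations are never observable}, Anal. PDE 16 (2023).
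\bibitem{LS} C. Letrouit and C. Sun, \emph{Observability of Baouendi--Grushin-type equations through resolvent estimates}, J. Inst. Math. Jussieu 22 (2023).
\bibitem{NX} J. Niu and S. Xiang, \emph{Small-time global controllability of NLS on torus with localized internal control}, arXiv:2612.33071.
\bibitem{RS} L. P. Rothschild and E. M. Stein, \emph{Hypoelliptic differential operators and nilpotent groups}, Acta Math. 137 (1976).
\end{thebibliography}

\end{document}
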